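\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\Try}{\textsc{Try}}
\newcommand{\Balance}{\textsc{Balance}}
\newcommand{\Step}{\textsc{Step}}

\title{Maximum Coverage $k$-Antichains and Chains:\\ Near-Linear Time on All but the Sparsest DAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an acyclic digraph $G=(V,E)$, the problem MA-$k$ (resp.\ MC-$k$) is to cover as many vertices as possible with $k$ antichains (resp.\ chains). The optimum is denoted $\alpha_k$ (resp.\ $\beta_k$). C\'aceres, Grigorjew, Jiamjitrak and Tomescu solved both problems and their Greene-Kleitman duals in $|E|^{1+o(1)}$ time. Near-linear time was known only for small parameter values or, with randomization, for $|E|\ge |V|^{1.5}$.

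We give the following deterministic exact algorithms for the four problems:
\begin{itemize}
\item An algorithm running in $\Ot(|E|)+|V|^{1+o(1)}$ time. This is \emph{near-linear for every $k$} once $|E|\ge|V|^{1+\delta}$, for any fixed $\delta>0$. It comes from a new bound of $\Ot(m)+n^{1+o(1)}$ for uncapacitated minimum cost flow, which also applies to bipartite matching.
\item Algorithms running in \emph{parameterized linear} time: $O((\alpha_k/k)(|V|+|E|))$ for MA-$k$ and its dual, and $O(k(|V|+|E|))$ for MC-$k$ and its dual.
\end{itemize}
We also answer a question of the same authors: for every $k\ge2$, the $k$ \texttt{greedy} antichains can cover as little as $(1-(1-1/k)^k)\alpha_k$ vertices, which is tight. Near-linear time on sparse DAGs remains open.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed acyclic graph (DAG). A set of vertices is a \emph{chain} if any two of them are joined by a directed path, and an \emph{antichain} if no two are. Maximum Coverage $k$-Antichains (MA-$k$) asks for at most $k$ disjoint antichains with the largest possible union, whose size is $\alpha_k$. Maximum Coverage $k$-Chains (MC-$k$) and $\beta_k$ are defined in the same way with chains.

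Each problem has a dual. The \emph{$k$-norm} of a partition $\mathcal S$ of $V$ is $\sum_{S\in\mathcal S}\min(|S|,k)$. The problems MCP-$k$ and MAP-$k$ ask for a partition of least $k$-norm into chains and into antichains, respectively. By the Greene-Kleitman (GK) theorems~\cite{GK,Greene}, their optima are $\alpha_k$ and $\beta_k$. The case $k=1$ gives the theorems of Dilworth and Mirsky.

For $k=1$, the problems MA-$1$ and MCP-$1$ can be solved in time $\Ot(\alpha_1|E|)$~\cite{Makinen}, $O(\alpha_1^2|V|+|E|)$~\cite{CCMRT} or $|E|^{1+o(1)}$~\cite{Caceres}. For general $k$, Frank~\cite{Frank} and Schrijver~\cite{Schrijver} proved the GK theorems through minimum cost flows. Kogan and Parter solved MC-$k$ in $|E|^{1+o(1)}$ time~\cite{KP22} (see also~\cite{Caceres}) and MA-$k$ in $(k|E|)^{1+o(1)}$ time~\cite{KP24}. C\'aceres, Grigorjew, Jiamjitrak and Tomescu~\cite{CGJT} then used Schrijver's networks to solve all four problems in $|E|^{1+o(1)}$ time. They also gave exact algorithms running in $\Ot(\alpha_k|E|)$ and $\Ot(\beta_k|E|)$ time, and $(1-1/e)$-approximations based on \texttt{greedy}.

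The factor $|E|^{o(1)}$ in these bounds comes from the flow solvers~\cite{CKLPPS,BCKLPPSS}, and it is larger than any polylogarithm. For a network with $n$ nodes and $m$ arcs, the alternative is the randomized $\Ot(m+n^{1.5})$-time algorithm of van den Brand et al.~\cite{B20,B21}. Newer solvers~\cite{CKLMP,KMPS,LW} are simpler or faster than the first almost-linear ones. To our knowledge, however, no near-linear bound was known for $m$ polynomially smaller than $n^{1.5}$, even for bipartite matching.

\subsection{Overview of our results}

Our main result moves the subpolynomial factor from the edges to the vertices.

\begin{theorem}\label{thm:main}
For every DAG $G=(V,E)$ and every $k$, the problems MA-$k$, MCP-$k$, MC-$k$ and MAP-$k$ can be solved deterministically in $\Ot(|E|)+|V|^{1+o(1)}$ time.
\end{theorem}

This bound implies the main theorem of~\cite{CGJT}. It is optimal up to logarithmic factors whenever $|E|\ge|V|^{1+\delta}$ for a fixed $\delta>0$. Only $|V|+1$ arcs of Schrijver's networks have capacities, so the theorem reduces to the following result on flows.

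\begin{theorem}\label{thm:flow}
Consider a feasible minimum cost flow instance with $n$ nodes and $m$ uncapacitated arcs, with integer demands and nonnegative integer costs of size $n^{O(1)}$. An optimal integral flow can be computed deterministically in $\Ot(m)+n^{1+o(1)}$ time.
\end{theorem}

To prove it, we run the dynamic min-ratio cycle solver of Chen et al.~\cite{CKLMP} on only $\Ot(n)$ arcs, which we choose while it runs. Some of these arcs, called \emph{links}, carry a quadratic penalty, so that their flow reveals their reduced cost. A short path of links then certifies, in polylogarithmic time, that another arc is not needed. An arc without such a path is handed to the solver. A potential function shows that $N$ links undergo only $\Ot(N)$ significant changes, however many small steps the solver makes. A spanner argument shows that $N=\Ot(n)$ links suffice, even though no link may serve in too many certificates.

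Several ingredients are borrowed. Descent along min-ratio cycles is due to~\cite{CKLPPS}, and inserting arcs under a barrier follows~\cite{BLS}. Generating few constraints and discarding them only when they become slack is the approach of cutting plane methods~\cite{AV}, used for matching in~\cite{BBEMN}. Our selection of links is a greedy spanner~\cite{ADDJS} with a congestion limit, in the spirit of the spanner in~\cite{CKLMP}. We analyze it with parallel-greedy graphs~\cite{HHT,BHHT} and with subsampling as used for fault-tolerant spanners~\cite{BP}.

The ideal statement would be $\Ot(|V|+|E|)$ time on all DAGs, and we do not prove it. On a DAG of height two, MCP-$1$ is maximum bipartite matching, and isolated vertices make any instance sparse. The remaining case would therefore give near-linear bipartite matching on all graphs. For sparse inputs we instead improve the parameterized bounds.

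\begin{theorem}\label{thm:param}
For $k\le|V|$, the problems MA-$k$ and MCP-$k$ can be solved in $O((\alpha_k/k)(|V|+|E|))$ time, and the problems MC-$k$ and MAP-$k$ in $O(k(|V|+|E|))$ time.
\end{theorem}

This is an elementary combination of successive shortest paths, as in~\cite{Frank}, with Dial's buckets~\cite{Dial}. Since $\alpha_k/k\le\alpha_1$ and $k\le\beta_k$, it improves both exact parameterized bounds of~\cite{CGJT}. It also finds exact solutions within the running times of their approximation algorithms.

Finally, \texttt{greedy} always covers a $1-(1-1/k)^k$ fraction of the optimum. For antichains, \cite{CGJT} shows that this is tight for $k=2,3$ and asks about larger $k$.

\begin{theorem}\label{thm:greedy}
For every $k\ge2$ there is a DAG in which $k$ \texttt{greedy} antichains, with worst-case tie-breaking, cover exactly $(1-(1-1/k)^k)\alpha_k$ vertices.
\end{theorem}

Section~\ref{sec:prelim} collects the reductions and tools. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:flow}. Sections~\ref{sec:param} and~\ref{sec:greedy} prove the other two theorems.

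\section{Preliminaries and Schrijver's reductions}\label{sec:prelim}

We assume $k\le|V|$, and $\Ot$ hides polylogarithmic factors. Following~\cite{Schrijver,CGJT}, we build a network with nodes $s$, $t$, and $v^{in},v^{out}$ for each $v\in V$. Its arcs are:
\begin{itemize}
\item uncapacitated arcs of cost $0$, namely $(s,v^{in})$, $(v^{in},v^{out})$ and $(v^{out},t)$ for $v\in V$, and $(u^{out},v^{in})$ for $(u,v)\in E$;
\item a \emph{covering arc} $e_v=(v^{in},v^{out})$ of cost $-1$ and capacity $1$ for each $v\in V$;
\item a \emph{return arc} $(t,s)$. In the \emph{$\alpha_k$ network} it is uncapacitated and has cost $k$. In the \emph{$\beta_k$ network} it has capacity $k$ and cost $0$.
\end{itemize}
For a circulation $f$, let $|f|$ be the flow on the return arc. Integer node labels $d$ are \emph{feasible} for $f$ if $d(y)\le d(x)+c(x,y)$ for every residual arc $(x,y)$. They exist exactly when $f$ has minimum cost. The next lemma is from~\cite{CGJT}. We prove it for arbitrary feasible labels, as Section~\ref{sec:param} needs.

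\begin{lemma}\label{lem:extract}
From an integral minimum cost circulation $f$ of the $\alpha_k$ network (resp.\ $\beta_k$ network), we can solve MA-$k$ and MCP-$k$ (resp.\ MC-$k$ and MAP-$k$) in $\Ot(|V|+|E|)$ time. If feasible labels are given, $O((|f|+1)|V|+|E|)$ time suffices. In the $\alpha_k$ network, $k|f|\le\alpha_k$.
\end{lemma}
\begin{proof}
Feasible labels $d$ can be found deterministically in near-linear time~\cite{HJS}. Let $S=\{v: f(e_v)=1\}$. Splitting $f$ into $s$-$t$ paths gives at most $|f|$ disjoint chains with union $S$. This takes $O((|f|+1)|V|+|E|)$ time directly, or near-linear time by~\cite{Caceres}.

Let $X=\{v: d(v^{out})<d(v^{in})\}$ and $\tau=d(s)-d(t)$. Labels do not increase along the uncapacitated arcs of cost $0$. Hence grouping $X$ by the value $d(v^{in})$ gives at most $\tau$ antichains. If $v\notin S$ then $e_v$ is residual, so $v\in X$. Along each of the $|f|$ paths, $d$ is constant except on covering arcs, where it drops by $0$ or $1$. Thus $|X\cap S|=\tau|f|$, which gives
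\[ |X|=|V\setminus S|+\tau|f| \qquad\text{and}\qquad |S|=|V\setminus X|+\tau|f|. \]
In the $\alpha_k$ network, $\tau\le k$, with equality if $|f|>0$. So $|X|=|V\setminus S|+k|f|$, which is at least the $k$-norm of the chains completed by singletons. In the $\beta_k$ network, $|f|\le k$, with equality if $\tau>0$. So $|S|=|V\setminus X|+k\tau$, which is at least the $k$-norm of the antichains completed by singletons. A chain meets an antichain at most once, so in each case both solutions are optimal.
\end{proof}

We use three algorithms as black boxes. The first is the deterministic $m^{1+o(1)}$-time algorithm for minimum cost flow with polynomially bounded integer data~\cite{BCKLPPSS}. The second is the following solver, stated with its quality parameter rescaled by its approximation factor.

\begin{lemma}[{\cite[Section 3]{CKLMP}}]\label{lem:solver}
There are $\gamma=n^{o(1)}$ and a deterministic data structure with parameters $q,\Gamma,\kappa>0$ that maintains a flow $y$ on an $n$-node multigraph whose arcs have lengths $\ell_e>0$ and gradients $g_e$. Write $\|\Delta\|_\ell=\sum_e\ell_e|\Delta_e|$. The data structure supports arc insertions and an operation \Step{}, which does one of the following.
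\begin{enumerate}
\item It certifies that $g^\top\Delta\ge-q\|\Delta\|_\ell$ for every circulation $\Delta$ (entries may have either sign).
\item It adds to $y$ a circulation $\Delta$ with $g^\top\Delta=-\Gamma$ and $\|\Delta\|_\ell\le\gamma\Gamma/q$, and it \emph{reports} some arcs with their flows. For every unreported arc, $\ell_ey_e$ has changed by at most $\kappa$ since the arc was last reported or inserted. The caller may then change the lengths and gradients of the reported arcs.
\end{enumerate}
If $T$ and all numerical values are polynomially bounded, then $T$ insertions and calls to \Step{} take total time $\gamma\,(n+T+T\Gamma/(q\kappa))$, including all reports and changes.
\end{lemma}

As in~\cite{CKLPPS,CKLMP}, numbers are stored with polylogarithmically many bits and we suppress rounding. The third black box is a distance oracle.

\begin{lemma}[\cite{HLS}]\label{lem:oracle}
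There is a deterministic data structure for an initially empty undirected $n$-node graph, with $n^{1+o(1)}$ setup time and $n^{o(1)}$ time per edge insertion or deletion, that answers the following query in $\Ot(\rho)$ time. Given $u,v$ and $\rho$, it returns a simple $u$-$v$ path of at most $\rho\log_2n$ edges, or correctly states that the distance from $u$ to $v$ exceeds $\rho$.
\end{lemma}

The oracle of~\cite[Theorem 1.1]{HLS} has stretch $2^{\mathrm{poly}(1/\varepsilon)}$, update time $O(n^\varepsilon)$ and query time $O(\varepsilon^{-4}\log\log n)$, and it outputs a walk in time linear in its length. Lemma~\ref{lem:oracle} is the case $\varepsilon=(\log\log n)^{-c}$ for a small constant $c>0$, after removing cycles from the walk. Parallel edges are handled by storing one representative.

We also need a bound on parallel-greedy graphs. We include the argument of Bodwin, Haeupler, Hershkowitz and Tan for our parameters.

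\begin{lemma}[\cite{BHHT}]\label{lem:pg}
Let a multigraph on $\nu\le2^L$ vertices be the union of a sequence of matchings. Suppose that no edge has its ends joined by a path of at most $2L$ edges from earlier matchings. Then it has at most $(L+1)\nu$ edges.
\end{lemma}
\begin{proof}
Call a walk \emph{monotone} if it has $L$ edges and they come from strictly increasing matchings. Suppose two distinct monotone walks have the same start and end, and delete their longest common suffix. The two last edges now share a vertex, so they lie in different matchings. The later one has its ends joined by fewer than $2L$ earlier edges, a contradiction. So there are at most $\nu^2$ monotone walks.

In any subgraph with $m'$ edges, put a token on each vertex and swap tokens along the matchings in order. Each edge is crossed once in each direction, so the routes of the tokens contain at least $2m'-L\nu$ distinct monotone walks. Now keep each of the $m$ edges with probability $1/2$. Taking expectations gives $m-L\nu\le2^{-L}\nu^2\le\nu$.
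\end{proof}

\section{MA-$k$ in Near-Linear Time}\label{sec:main}

\subsection{Phases and parameters}

Take an instance of Theorem~\ref{thm:flow} with arcs $A$, costs $c$ and demands $b$, where $b_v$ is the required net inflow at $v$. Let $U=n^{O(1)}$ bound the costs and $\|b\|_1$. Delete loops, and keep only the cheapest of any parallel arcs. Add a \emph{root} $o$, joined to every node in both directions by arcs of cost $nU$. Since the instance was feasible, no optimal flow uses the root: cancelling two root arcs along a simple cycle saves more than it costs. From now on $n$ and $m$ include the root and its arcs, so $n\le m\le n^2$.

For a node potential $\pi$ and an arc $a=(u,v)$, the \emph{reduced cost} is $r_a(\pi)=c_a+\pi_u-\pi_v$. Every flow $x$ with demands $b$ satisfies
\begin{equation}\label{eq:dual}
c^\top x=\sum_a r_a(\pi)\,x_a+b^\top\pi .
\end{equation}
The \emph{gap} of a feasible flow is its cost minus the optimal cost. A flow is \emph{basic} if it is feasible, it is integral, and its support is a forest. A basic flow carries at most $U$ units on each arc. The algorithm consists of phases of the following kind.

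\begin{lemma}\label{lem:phase}
Given a basic flow of gap at most $\Lambda$, where $1\le\Lambda\le nU^2$, we can compute a basic flow of gap at most $\Lambda/2$ in $\Ot(m)+n^{1+o(1)}$ time.
\end{lemma}

We now describe one phase. Let $Z$ be the least power of two with $Z\ge n^6U$, let $L=\log_2Z=\Theta(\log n)$, and set
\begin{gather*}
h=2L^2,\qquad \xi=\frac1{512L},\qquad \epsilon=\frac{\xi}{3h},\qquad \zeta=\frac{\epsilon^2}{2},\qquad \theta=\frac{\zeta}{64L},\\
K=\frac{2000L^4}{\zeta},\qquad N=40L^2Kn,\qquad R=\frac{50N}{\zeta},\\
Y=Z^2,\qquad \eta=Z^{-3},\qquad \sigma_j=Z^22^{-j}\quad(0\le j\le4L).
\end{gather*}
Here $N$ will bound the number of links, and $R$ the number of changes to them. Both are $\Ot(n)$. We assume that $n$ is large enough for all $\Ot(n)$ quantities below to be at most $n^2$.

Multiply all costs by $6N/\Lambda$. The given flow now has gap at most $6N$, our goal is gap at most $3N$, and all costs are at most $Z/4$. For the analysis only, fix an optimal dual solution $\pi^*$ with $\pi^*_o=0$, and write $r^*=r(\pi^*)\ge0$. The root arcs force $|\pi^*_v|\le Z/4$, so $r^*_a\le Z$. By~\eqref{eq:dual}, the gap of a feasible flow $x$ is $\sum_ar^*_ax_a$.

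\subsection{Copies and links}

The solver of Lemma~\ref{lem:solver} works on \emph{copies} of arcs. A copy $e$ has the ends and cost of its arc, and it carries flow $y_e>0$. Initially there is one copy of each arc in the support of the given flow, carrying that flow, and one further copy of each root arc, carrying $\eta$. Whenever we add flow to a copy ourselves, we store the amount as an offset outside the solver. Such additions perturb the demands slightly, and we repair this at the end.

A copy is either \emph{plain} or a \emph{link} of some \emph{layer} $j\in\{0,\dots,4L\}$. All copies start plain. For a link of layer $j$ we write $z_e=\sigma_jy_e$, and we store an \emph{anchor} $\bar z_e$. Each copy has a convex penalty
\[
\phi_e(y_e)=\begin{cases}
\theta\,\bigl(y_e/Y-1-\ln(y_e/Y)\bigr) & \text{if $e$ is plain},\\[2pt]
\tfrac12z_e^2-z_e+\tfrac12(z_e-\bar z_e)^2 & \text{if $e$ is a link}.
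\end{cases}
\]
The penalty of a link is at least $-1/2$. The penalty of a plain copy is nonnegative, and for $\eta\le y_e\le Y$ it is at most $\theta\ln(Y/\eta)\le4L\theta=\zeta/16$. Our potential is
\[ \Phi=\sum_e\bigl(r^*_ey_e+\phi_e(y_e)\bigr). \]

Let $\tilde y_e$ be the flow of $e$ just after it was last inserted or refreshed, and for a link of layer $j$ let $\tilde z_e=\sigma_j\tilde y_e$. We give the solver the gradient $g_e=c_e+\phi_e'(\tilde y_e)$. The length is $\ell_e=\theta/\tilde y_e$ for a plain copy and $\ell_e=\sigma_j$ for a link of layer $j$. The solver's parameters are
\[ q=\epsilon,\qquad \kappa=\theta\epsilon/(8\gamma),\qquad \Gamma=\epsilon\kappa/\gamma. \]

The procedure \Balance{} calls \Step{} until it returns a certificate. We run it once at the start of the phase. The procedure $\Try(a,j)$ inserts a new plain copy of $a$ with flow $\eta$ and runs \Balance{}. This copy is \emph{on trial} until it is promoted or the call ends. Each reported copy $e$ is \emph{refreshed} by applying the first rule below that fits, if any, and then updating $\tilde y_e$, $g_e$ and $\ell_e$.
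\begin{itemize}
\item \emph{Promotion.} If $e$ is on trial in $\Try(a,j)$ and $\sigma_jy_e\ge\zeta$, it becomes a link of layer $j$ with $\bar z_e=z_e$.
\item \emph{Retirement.} If $e$ is a link and $z_e<\zeta/8$, it becomes plain for good.
\item \emph{Reset.} If $e$ is a link and $|z_e-\bar z_e|\ge\epsilon$, we set $\bar z_e=z_e$.
\item \emph{Doubling.} If $e$ is plain and $y_e<\eta$, we double $y_e$.
\end{itemize}
Promotions, retirements and resets are called \emph{events}.

Before a step, $\ell_e|y_e-\tilde y_e|\le\kappa$, and a step has $\|\Delta\|_\ell\le\gamma\Gamma/\epsilon=\kappa$. So at all times $\ell_e|y_e-\tilde y_e|\le2\kappa$. Together with the rules, this gives the invariants
\begin{equation}\label{eq:inv}
\begin{aligned}
\text{plain copies:}&\quad \tilde y_e\ge\eta,\quad |y_e-\tilde y_e|\le\tilde y_e/4,\quad\text{and }\sigma_j\tilde y_e<\zeta\text{ while on trial};\\
\text{links:}&\quad \tilde z_e\ge\zeta/8,\quad |\tilde z_e-\bar z_e|<\epsilon,\quad |z_e-\tilde z_e|\le\zeta/16 .
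\end{aligned}
\end{equation}

The \emph{quote} of a link of layer $j$ is $p_e=\sigma_j(1-\bar z_e)$. It changes only at a reset. A \emph{$j$-path for} $a=(u,v)$ is a simple path $P$ from $u$ to $v$ made of at most $h$ links of layer $j$, with directions ignored. Let $\chi_e=1$ if $P$ traverses $e$ forwards and $\chi_e=-1$ otherwise. By telescoping, every $\pi$ satisfies
\begin{equation}\label{eq:path}
r_a(\pi)=c_a+\sum_{e\in P}\chi_e\bigl(r_e(\pi)-c_e\bigr).
\end{equation}
We estimate this quantity by $\price(a,P)=c_a+\sum_{e\in P}\chi_e(p_e-c_e)$. The next lemma shows that the estimate is accurate. The potential $\pi$ in it is never computed.

\begin{lemma}\label{lem:balanced}
Whenever \Balance{} ends, there is a potential $\pi$ such that $r=r(\pi)$ satisfies:
\begin{enumerate}
\item[(a)] $\frac34\theta/\tilde y_e-\theta/Y\le r_e\le2\theta/\tilde y_e$ for every plain copy $e$;
\item[(b)] $|r_e-p_e|\le3\epsilon\sigma_j$ for every link $e$ of layer $j$;
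\item[(c)] $|\pi_v|\le Z$ for every node $v$, and $r_a\le Z$ for every arc $a$;
\item[(d)] $|r_a-\price(a,P)|\le\xi\sigma_j$ for every arc $a$ and every $j$-path $P$ for $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each copy weight $g_e+\epsilon\ell_e$ and its reverse weight $-g_e+\epsilon\ell_e$. By the certificate there is no negative cycle. So there is a potential $\pi$ with $\pi_o=0$ and $|r_e+\phi'_e(\tilde y_e)|\le\epsilon\ell_e$ for all copies. For a plain copy, $\phi_e'(\tilde y_e)=\theta/Y-\theta/\tilde y_e$, which gives (a). For a link, $\phi_e'(\tilde y_e)=-p_e+2\sigma_j(\tilde z_e-\bar z_e)$, which gives (b) by~\eqref{eq:inv}. The initial copies of the root arcs stay plain, so these arcs have $r\ge-1$. Hence $|\pi_v|\le Z/4+1$, which gives (c). Part (d) follows from (b), \eqref{eq:path} and $3\epsilon h=\xi$.
\end{proof}

Call an arc $a$ \emph{cheap for layer $j$} if $j=0$, or if it has a $(j-1)$-path $P$ with $\price(a,P)<\xi\sigma_{j-1}$. We call $\Try(a,j)$ only when $a$ is cheap for layer $j$.

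\begin{lemma}\label{lem:event}
Every completed call to \Try{} contains an event.
\end{lemma}
\begin{proof}
Suppose that $\Try(a,j)$ contains none. At its end the new copy is still plain, with $\tilde y_e<\zeta/\sigma_j$. Since $\sigma_jY\ge1\ge4\zeta$, Lemma~\ref{lem:balanced}(a) gives
\[ r_a\ge\tfrac34\,\theta\sigma_j/\zeta-\theta/Y\ge\theta\sigma_j/(2\zeta)=4\xi\sigma_j . \]
For $j=0$ this exceeds $Z$, contradicting (c). For $j>0$, the path that made $a$ cheap still exists and has the same price. Then (d) gives $r_a<2\xi\sigma_{j-1}=4\xi\sigma_j$, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:potential}
As long as the number of links has never exceeded $N+1$, we have $\Phi\le7N$. Moreover, there have been at most $R$ events, at most $R$ calls to \Try{} and at most $16N/\theta$ doublings, and the solver has used $n^{1+o(1)}$ time.
\end{lemma}
\begin{proof}
There are at most $3n$ initial copies, so initially $\Phi\le6N+3n\zeta/8\le7N-1$. By the bound on the number of links, $\Phi\ge-N$ throughout. We now bound each kind of change to $\Phi$.

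\emph{Steps.} Whenever $\ell_e|y-\tilde y_e|\le2\kappa$, we have $|\phi'_e(y)-\phi'_e(\tilde y_e)|\le(4\kappa/\theta)\ell_e$. For a plain copy this holds because the left side equals $\ell_e|y-\tilde y_e|/y$ and $y\ge\frac34\tilde y_e$. For a link it holds because the left side equals $2\ell_e^2|y-\tilde y_e|$. A circulation has the same cost under $r^*$ and under $c$. So a step changes $\Phi$ by at most $-\Gamma+(4\kappa/\theta)\gamma\Gamma/\epsilon=-\Gamma/2$.

\emph{Doublings.} The change is at most $(Z+\theta/Y)\eta-\theta\ln2\le-\theta/2$.

\emph{Insertions.} The change is at most $Z\eta+\zeta/16\le\zeta/8$.

\emph{Promotions.} Here $\zeta\le z_e\le\frac54\zeta$ by~\eqref{eq:inv}, and the old penalty is nonnegative. The change is at most $z_e^2/2-z_e\le-\frac78\zeta$.

\emph{Resets.} The change is at most $-\epsilon^2/2=-\zeta$.

\emph{Retirements.} Here $\zeta/16\le z_e<\zeta/8$, so $\eta\le y_e\le Y$. The old penalty is at least $-z_e$ and the new one is at most $\zeta/16$. The change is at most $\frac3{16}\zeta$.

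By Lemma~\ref{lem:event}, we can charge the insertion made by each call to \Try{}, except possibly the current call, to an event in that call. The net changes are then at most $-\frac34\zeta$ per promotion, $-\frac78\zeta$ per reset and $\frac5{16}\zeta$ per retirement. Each retirement follows the promotion of the same copy, so the average per event is at most $-\frac7{32}\zeta\le-\zeta/5$. Therefore
\[ -N\le\Phi\le7N-\tfrac{\zeta}{5}\cdot\#\text{events}-\tfrac{\Gamma}{2}\cdot\#\text{steps}-\tfrac{\theta}{2}\cdot\#\text{doublings}. \]
This gives at most $40N/\zeta$ events, and hence at most $R$ calls to \Try{}. It also gives at most $16N/\theta$ doublings and at most $16N/\Gamma=n^{1+o(1)}$ steps. Each penalty is at most $8N$, so with~\eqref{eq:inv} all flows, lengths and gradients are polynomially bounded. Lemma~\ref{lem:solver} now gives the time bound.
\end{proof}

A $j$-path $P$ for $a$ is a \emph{witness} for $a$ if $\price(a,P)\ge\xi\sigma_j$ or $j=4L$. It remains a witness until one of its links is reset or retired.

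\begin{lemma}\label{lem:gap}
Suppose that \Balance{} has ended, the number of links has never exceeded $N$, and every arc has a witness. Then the arcs that have copies support a feasible flow of gap at most $3N$.
\end{lemma}
\begin{proof}
Take $\pi$ and $r$ from Lemma~\ref{lem:balanced}. We first show that $r_a\ge-1/Z$ for every arc $a$. If its witness $P$ has price at least $\xi\sigma_j$, then $r_a\ge0$ by (d). Otherwise $P$ lies in the last layer, whose scale is $\sigma=Z^{-2}$. Since $\Phi\le7N$, each link satisfies $r^*_ey_e+\frac12(z_e-1)^2\le8N$. For $e\in P$, using~\eqref{eq:inv} and (b), this gives $r^*_e\le128N\sigma/\zeta$ and $|r_e|\le5\sqrt N\sigma$. Applying~\eqref{eq:path} to both $\pi$ and $\pi^*$,
\[ r_a=r^*_a+\sum_{e\in P}\chi_e(r_e-r^*_e)\ge-133hN\sigma/\zeta\ge-1/Z. \]
A basic optimal flow has total value at most $nU\le Z$ over all arcs. So by~\eqref{eq:dual}, the optimal cost is at least $b^\top\pi-1$.

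Next we bound $\sum_er_ey_e$. There are at most $3n+R\le2R$ plain copies. By (a), each contributes at most $3\theta$, for a total of at most $6\theta R\le N/2$. By (b) and~\eqref{eq:inv}, each link contributes at most $z_e(1+5\epsilon-z_e)\le1/2$. Hence $\sum_er_ey_e\le N$.

The flow $y$ meets some demands $b'$. Each copy and each doubling has perturbed the demands by at most $2\eta$ in $\ell_1$ norm, so $\|b'-b\|_1\le Z^{-2}$. By~\eqref{eq:dual} and (c), $c^\top y\le N+b^\top\pi+1$. Routing $b-b'$ through the root costs at most $1$ more. The resulting feasible flow has gap at most $N+3\le3N$.
\end{proof}

\subsection{Finding witnesses for all arcs}

Let $C=\lceil m/n\rceil$. At each node, divide the incident arcs into groups of at most $C$ arcs, called \emph{ports}. Each arc belongs to two ports, one at each end. With as few groups as possible, there are at most $n+2m/C\le3n$ ports. For each layer we keep an oracle from Lemma~\ref{lem:oracle} on its links, and we query it with $\rho=2L$. It therefore returns a path of at most $h$ links, or states that there is no path of at most $2L$ links.

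An arc is either \emph{open}, or \emph{settled} with a stored witness. Initially all arcs are open. When a link is reset or retired, every arc whose witness contains it is \emph{released} and becomes open. We work in \emph{rounds}, and we keep some finished rounds on a stack, as in the logarithmic method~\cite{BS}. While open arcs exist, we repeat the following.

\begin{enumerate}
\item While the stack is nonempty and the number of open arcs exceeds $3/4$ of the batch size of the top round, pop that round and reopen the arcs still settled by it.
\item Start a round whose \emph{batch} $B$ is the set of open arcs. Unmark all ports and set all link \emph{loads} to $0$. Process the arcs $a\in B$ in turn, skipping $a$ if one of its ports is marked. Otherwise, for $j=0,1,\dots,4L$, query the oracle of layer $j$ on the ends of $a$:
\begin{enumerate}
\item If no path is returned, call $\Try(a,j)$, mark both ports of $a$, and go to the next arc.
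\item If the returned path $P$ is a witness, settle $a$ with $P$ and add $1$ to the load of each link of $P$. A link whose load reaches $C$ is \emph{full}, and it leaves its oracle until the round ends. Go to the next arc.
\item Otherwise $a$ is cheap for layer $j+1$, and we continue with that layer.
\end{enumerate}
\item If the round settled at least $|B|/2$ arcs, counting those since released, push it on the stack. Otherwise reopen the arcs still settled by it.
\end{enumerate}

Let $B_w$ be the batch of round $w$, and let $F_w$ be the set of links that become full in that round.

\begin{lemma}\label{lem:rounds}
As long as the number of links has never exceeded $N+1$, we have $\sum_w|B_w|\le5L^2CR$ and $\sum_w|F_w|\le10L^4R$.
\end{lemma}
\begin{proof}
Call a round \emph{live} if it is running or on the stack. By Step 1, the batch of each live round has at most $3/4$ the size of the previous live batch. So at most $1+\log_{4/3}m\le L$ rounds are live at once. Each link thus lies on at most $CL$ stored witnesses. By Lemma~\ref{lem:potential}, there are at most $CLR$ releases in total. We split the rounds into three classes.

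Suppose a finished round was not pushed. Then more than half of its batch was skipped or tried, and all these arcs belong to marked ports. So $|B_w|$ is at most $4C$ times the number of calls to \Try{} in the round. These rounds contribute at most $4CR$.

Suppose a round was popped. At that moment more than $\frac34|B_w|$ arcs were open. At most $\frac12|B_w|$ of them are arcs of $B_w$ that the round did not settle. Each of the others was settled by this round or by one below it on the stack, and was released while this round was live. Each release is counted by at most $L$ rounds, so the popped rounds contribute at most $4L\cdot CLR$.

The live rounds contribute at most $4m\le4CR$. The total is at most $(4L^2+8)CR\le5L^2CR$. Finally, each settled arc adds at most $h$ to the loads, so $|F_w|\le h|B_w|/C$.
\end{proof}

The preceding lemmas assume a bound on the number of links. We now show that this bound is never violated.

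\begin{lemma}\label{lem:links}
The number of links never exceeds $N$.
\end{lemma}
\begin{proof}
Consider the first moment with $N+1$ links. Lemma~\ref{lem:rounds} applies up to this moment. Let $S_j$ be the set of links of layer $j$ at this moment, and let $F_{w,j}$ be the part of $F_w$ in layer $j$. View each link as an edge between the two ports of its arc.

Because of the marks, the links created in any one round form a matching on the ports. Now let $e\in S_j$ be created in round $w$. When its arc was queried, every link of $S_j\setminus F_{w,j}$ from an earlier round was in the oracle of layer $j$, and the oracle returned no path. So these links contain no path of at most $2L$ edges between the ends of $e$. This holds for nodes, and therefore also for ports.

Select each round independently with probability $1/K$, and keep the links of $S_j$ created in selected rounds. Then discard every kept link that belongs to $F_{w,j}$ for some selected round $w$ later than its own. Discarding a link requires two distinct rounds to be selected. So the expected number of remaining links is at least $|S_j|/K-\sum_w|F_{w,j}|/K^2$. The remaining links always satisfy the hypothesis of Lemma~\ref{lem:pg}, so there are at most $3n(L+1)\le4Ln$ of them. Hence
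\[ |S_j|\le4LKn+\frac1K\sum_w|F_{w,j}|. \]
Summing over the at most $5L$ layers and using Lemma~\ref{lem:rounds},
\[ N+1\le20L^2Kn+\frac{10L^4R}{K}=\frac N2+\frac N4, \]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
By Lemma~\ref{lem:links}, Lemmas~\ref{lem:potential} and~\ref{lem:rounds} hold throughout. Batches are nonempty, so the rounds terminate, and then every arc has a witness.

Each arc in a batch costs $O(L)$ queries of polylogarithmic time. Storing and deleting witnesses and resetting marks and loads can be charged to these queries. Together this is $\Ot(CR)=\Ot(m)$ time. The oracles receive $O(R+\sum_w|F_w|)=\Ot(n)$ updates, which take $n^{1+o(1)}$ time. The solver also takes $n^{1+o(1)}$ time.

Only $\Ot(n)$ arcs have copies. We solve the instance restricted to these arcs exactly, with the original costs, in $n^{1+o(1)}$ time~\cite{BCKLPPSS}. By Lemma~\ref{lem:gap}, the resulting integral flow has scaled gap at most $3N$, that is, original gap at most $\Lambda/2$. Every undirected cycle in its support has cost zero. We insert its arcs one at a time into a link-cut forest~\cite{ST}, cancelling each cycle that appears until one of its arcs is empty. This gives a basic flow of the same cost in $\Ot(n)$ time.
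\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Routing all demands through the root gives a basic flow of gap at most $nU^2$. After $O(\log n)$ applications of Lemma~\ref{lem:phase}, the gap is below $1$. Since it is an integer, it is $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In the $\alpha_k$ and $\beta_k$ networks, at most $|V|+1$ arcs have a capacity, and all other arcs have nonnegative cost. Take such an arc $(u,v)$, with capacity $\mu$ and cost $c\le0$. Replace it by a new node $w$ of demand $\mu$ and two uncapacitated arcs: $(u,w)$ of cost $0$ and $(v,w)$ of cost $-c$. Lower the demand of $v$ by $\mu$. Sending $x$ units along the old arc corresponds to sending $x$ along $(u,w)$ and $\mu-x$ along $(v,w)$, and the costs differ by a constant. The new instance is feasible and has $O(|V|)$ nodes and $O(|V|+|E|)$ arcs. Apply Theorem~\ref{thm:flow} and then Lemma~\ref{lem:extract}.
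\end{proof}

\section{MA-$k$ in Parameterized Linear Time}\label{sec:param}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
Remove the return arc and start from the zero flow. Repeatedly send one unit along a shortest $s$-$t$ path of the residual graph. Let $d$ denote the residual distances from $s$. Every node is reachable by uncapacitated arcs of cost $0$, and the only negative arcs are the covering arcs. Hence $-|V|\le d\le0$ at all times.

The first distances take linear time, because the network is acyclic. After an augmentation, the previous distances are still feasible labels. Under the corresponding reduced costs, the new distances are integers in $[0,|V|]$. So Dijkstra's algorithm with one bucket per value~\cite{Dial} finds them in $O(|V|+|E|)$ time.

For the $\beta_k$ network, stop after $k$ augmentations. The return arc is then saturated and $d(t)\le d(s)$, so $d$ is feasible for the resulting circulation $f$.

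For the $\alpha_k$ network, stop as soon as $d(t)\ge-k$. If no augmentation took place, $d$ is feasible. Otherwise, let $d^-$ be the distances before the last augmentation, so that $d^-(t)<-k$. Put
\[ d^*=\min\bigl(d,\ d^--k-d^-(t)\bigr). \]
A pointwise minimum of feasible labels is feasible. Moreover $d^*(s)=0$ and $d^*(t)=-k$, so $d^*$ also respects the return arc and its reverse.

In both cases $f$ has minimum cost, and we have spent $O((|f|+1)(|V|+|E|))$ time. Lemma~\ref{lem:extract} gives the solutions within the same bound. Finally, $|f|=k$ in the $\beta_k$ network, and $|f|\le\alpha_k/k$ in the $\alpha_k$ network, where $\alpha_k/k\ge1$.
\end{proof}

\section{Limitations of Greedy on Antichains}\label{sec:greedy}

In each step, \texttt{greedy} takes an antichain with the largest number of uncovered vertices.

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Write $[k]=\{1,\dots,k\}$, and let $V=[k]^k\times[k]$. Add an edge from $(x,i)$ to $(y,i')$ if $i<i'$ and, for every $j\in[k]$,
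\[ x_j\le i\quad\Longrightarrow\quad y_j<i'. \]
This relation is acyclic and transitive. Each of the $k$ \emph{rows} $[k]^k\times\{i\}$ is an antichain, so $\alpha_k=|V|=k^{k+1}$. Each set $X_j=\{(x,i):x_j=i\}$ is also an antichain. We show that \texttt{greedy} may choose $X_1,\dots,X_k$ in this order.

After $X_1,\dots,X_t$ have been chosen, the uncovered set is $V_t=\{(x,i):x_j\ne i\text{ for all }j\le t\}$. For $\omega\in[k-1]^t\times[k]^{k-t}$ and $i\in[k]$, define $x(\omega,i)\in[k]^k$ by
\[ x_j(\omega,i)=\begin{cases}\omega_j+1&\text{if $j\le t$ and $\omega_j\ge i$},\\ \omega_j&\text{otherwise}.\end{cases} \]
For each $i$, the map $\omega\mapsto(x(\omega,i),i)$ is a bijection onto row $i$ of $V_t$. Let $i<i'$. If $x_j(\omega,i)\le i$, then $\omega_j\le i<i'$, and so $x_j(\omega,i')=\omega_j<i'$. Thus, for fixed $\omega$, the $k$ vertices $(x(\omega,i),i)$ form a chain.

It follows that $V_t$ is partitioned into $(k-1)^tk^{k-t}$ chains, and no antichain contains more uncovered vertices than this. For $t<k$, the antichain $X_{t+1}$ contains exactly this many, so \texttt{greedy} may choose it. After $k$ steps, $k(k-1)^k=(1-1/k)^k\alpha_k$ vertices remain uncovered.
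\end{proof}

\end{document}
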